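# Overconvergence implies algebraicity in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety of any dimension in characteristic $p$, $D$ a strict normal crossings divisor, and $E$ an overconvergent $F$-isocrystal on $X\setminus D$, possibly wildly ramified. Suppose that $p$ is large compared with the projective embedding of $(X,D)$ and with the rank and ramification of $E$. We prove that $E$ comes from an algebraic integrable connection on a lift of $(X,D)$ to characteristic zero, whose formal slopes are the ramification slopes of $E$. If the monodromy group of $E$ is connected and semisimple, it is the differential Galois group of this connection.

**Contents.** Introduction. Notations. 1. Irregular values in large characteristic. 2. Continuation of a connection towards the boundary. 3. Overconvergence implies algebraicity.

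## Introduction

Berthelot's arithmetic $\mathcal D$-modules [Be] are the coefficients of $p$-adic cohomology. Although they are modules over rings of differential operators of infinite order, they have strong finiteness properties. Caro [Ca] showed that a module which is overcoherent after any base change is holonomic. Caro and Tsuzuki [CT] showed that overconvergent $F$-isocrystals are overholonomic, and that overholonomic $F$-complexes are exactly those built from such isocrystals by dévissage.

These objects therefore behave like algebraic holonomic $\mathcal D$-modules in characteristic zero. We ask whether they come from them. For the building blocks, the question is whether an overconvergent $F$-isocrystal is defined by algebraic differential equations.

Let $X$ be smooth, projective and connected over an algebraically closed field $k$ of characteristic $p$. Let $D$ be a strict normal crossings divisor and $E$ an overconvergent $F$-isocrystal on $X\setminus D$, with coefficient field $K$. We say that $(X,D,E)$ has *complexity at most $c$* if:

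- $X$ and $D$ are cut out in $\mathbb P^c_k$ by forms of degree at most $c$;
- the rank of $E$ and its ramification slopes along the components of $D$ are at most $c$.

**Theorem.** *For every $c$ there is an integer $p_0(c)$ with the following property. If $p>p_0(c)$ and $(X,D,E)$ has complexity at most $c$, there exist a smooth projective lift $(\mathcal X,\mathcal D)$ over $W(k)$, with relative normal crossings, and an algebraic vector bundle $M$ with integrable connection on $(\mathcal X\setminus\mathcal D)_K$, such that:*

1. *$M$ is isomorphic to $E$ on a strict neighbourhood of the tube of $X\setminus D$;*
2. *along each component of $\mathcal D_K$, the formal slopes of $M$ are the ramification slopes of $E$;*
3. *for $a+b\le c$, the connections $M^{\otimes a}\otimes M^{\vee\otimes b}$ and $E^{\otimes a}\otimes E^{\vee\otimes b}$ have the same horizontal sections.*

Some condition on $p$ is necessary, since $X$ need not lift [Se]. We do not make $p_0(c)$ explicit, and the lift may depend on $E$. We do not compare higher cohomology groups.

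On curves, algebraization holds for every $p$. This is a theorem of Christol and Mebkhout [CM]; see also Matsuda [Ma]. For tame $E$ on a pair that lifts, it follows from the logarithmic extension theorems of Kedlaya [K3] and Shiho [Sh], together with GAGA. We know of no earlier general result for wild ramification in dimension at least two. There, truncating the connection matrices destroys integrability. Semistable reduction [K4] removes the wild ramification, but only on a variety that need not lift.

Our starting point is that, for large $p$, the Frobenius structure continues $E$ canonically very far into the tube of $D$. At that depth $E$ splits by elementary spectral arguments. We fill in each summand with a meromorphic model, whose polar part must first be lifted to characteristic zero. It is enough to do this outside codimension three.

Several tools are adapted from earlier work:

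- Frobenius antecedents are due to Christol and Dwork [CD].
- The use of convexity and of $\operatorname{End}E$ to remove turning points follows Kedlaya [K2, K6]; see also Kato [Kt] and Mochizuki [Mo].
- The projectors of 2.2.2 are a quantitative form of those in [K3, Sh].
- Lemma 2.3.1 is a variant of Grothendieck's algebraization results, in the spirit of [BJ].

The paper has three parts. The first shows that the polar parts of $E$ have bounded complexity, removes turning points in codimension two, and lifts the resulting data. The second contains the $p$-adic analysis. The third proves the theorem and applies it to arithmetic $\mathcal D$-modules and monodromy groups.

## Notations

We put $W=W(k)$ and assume $p>2$. The field $K$ is finite over $W[1/p]$, has uniformizer $\varpi$, and contains $\pi$ with $\pi^{p-1}=-p$. We put $\omega=|\pi|=p^{-1/(p-1)}$. Frobenius structures refer to an automorphism $\sigma$ of $K$ that lifts a power of Frobenius and fixes $\pi$.

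A *pair* is a smooth variety with a strict normal crossings divisor, whose components we call *branches*. Lifts are taken over $W$. Local coordinates $t_1,\dots,t_n$ are chosen so that each $t_i$ is a unit or defines a branch, and the boundary is $t_1\cdots t_n=0$. We write
$$\theta_i=t_i\,\partial/\partial t_i,\qquad \Omega(T)=\{|t_1\cdots t_n|\ge\omega^T\}.$$

For $f$ regular off the boundary of a lift, we put $\mathcal L(f)=(\mathcal O,d+\pi\,df)$. It realizes Dwork's $F$-isocrystal attached to the reduction of $f$.

By the *maximum principle* we mean that the norm on a finite projective module over a reduced affinoid algebra is equivalent to the maximum of its norms at the Shilov points.

We fix $c$ and put $e=(c^2)!$. In Chapter 1 all isocrystals have rank at most $c^2$.

## 1. Irregular values in large characteristic

### 1.1. Preliminaries: slopes and local structure

**1.1.1.** Let $Z$ be a branch with equation $x$. Locally its tube is the product of $\mathcal Z_K$ with the open unit disc. Let $L$ be the completion of the function field of $\mathcal Z_K$ for the Gauss norm. The *generic disc* $\Delta_Z$ is the open unit disc over $L$. "Near the rim" means on some annulus $\rho_0<|x|<1$ of $\Delta_Z$.

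If $E$ has rank $r$, its *slopes* $s_1\ge\dots\ge s_r\ge0$ along $Z$ are the differential breaks of [K1]. Thus the toric radii of convergence at $|x|=\rho$, for all $n$ derivations together, are $\rho^{s_i}$ near the rim. Put $F_i=s_1+\dots+s_i$. We use the following results of Kedlaya.

**(S1)** [K1, §2; K2]. The slopes lie in $\frac1{r!}\mathbb Z$, and $E$ decomposes by slopes near the rim. The slopes depend only on the valuation of $Z$, and we extend them homogeneously to its multiples. They are then unchanged by étale pullback and by extracting roots of order prime to $p$. If a module of pure slope $s$ is tensored with a rank one module of slope $s'$, the slopes are at most $\max(s,s')$, with equality if $s\ne s'$.

**(S2)** [K2, Theorem 3.4.6]. On the cone of monomial valuations attached to a normal crossings divisor containing the boundary, each $F_i$ is continuous and convex.

**1.1.2.** A connection $R$ near the rim is *regular* if it has slope $0$ and has a basis in which all the $\theta_i$ have matrices over $L$, the eigenvalues of $\theta_x$ lying in $\mathbb Z_{(p)}\cap[0,1)$.

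This basis defines the canonical logarithmic extension $\overline R$ to $\Delta_Z$ (compare [K3, §3], [Sh]). Its toric radii equal $1$ at every Gauss point $|x|=\rho$. Hence the Taylor isomorphism shows that $\overline R$ is independent of the coordinates. Also, at each such point there is a norm for which all the $\theta_i$ have norm at most $1$. If $f$ has no pole along $Z$, then $\mathcal L(f)$ is regular and is its own canonical extension.

**1.1.3.** A *chart* of a pair is an affine scheme étale over the cover obtained locally by adjoining $e$-th roots of equations of the branches. It is again a pair. A lift of the pair determines a formal lift of each chart.

**Proposition 1.1.4.** *Suppose $p>e^2$ and $p>es_1$. On a chart at the generic point of $Z$ there are functions $f_1,\dots,f_r$, with poles of orders $es_1,\dots,es_r$, such that near the rim*
$$E\simeq\bigoplus_f\mathcal L(f)\otimes R_f.\tag{1}$$
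*Here $f$ runs through the classes of the $f_j$ modulo functions without pole, and $R_f$ is regular, of rank equal to the multiplicity of $f$. The multiset of classes is unique.*

We call these classes the *irregular values*, or simply the *values*, of $E$ on $Z$. By uniqueness, the Galois group permutes them.

*Proof.* We use the local monodromy theorem for imperfect residue fields [K1, §3], recalled in [Oh, §1.7]. After enlarging $K$, the connection $E$ is near the rim a successive extension of connections attached to Galois representations of $k(Z)((x))$ with finite inertia. The slopes are their logarithmic ramification breaks [Xi].

Since $r<p$, wild inertia acts through at most $r$ characters, which tame inertia permutes. After adjoining $x^{1/e}$, each of them is fixed by inertia, so it extends to a character of inertia of $p$-power order. Its conductor is some $es_j<p$. A character of order at least $p^2$ has conductor at least $p$. So ours is the Artin–Schreier character of a function $f$ with pole order $es_j$, which we may take on a chart.

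Let $R_f$ be the slope $0$ summand of $E\otimes\mathcal L(-f)$. It is a successive extension of tame objects, so it has rational exponents. The $p$-adic Fuchs theorem [K5, Theorem 13.6.1] puts $\theta_x$ in the required form, and integrability makes the other matrices independent of $x$.

Finally, a function with pole order between $1$ and $p-1$ gives a connection of that slope. So distinct terms of (1) have no common subquotient. This gives both the decomposition and uniqueness. ∎

### 1.2. Variation at a point of codimension two

We keep the hypotheses of 1.1.4. Let $z\in Z$ be a point of codimension two in the pair. Let $x,y$ be regular parameters at $z$, where $y$ defines the second branch through $z$ if there is one. Put $Z'=\{y=0\}$. If $Z'$ is not a branch, its slopes are zero.

Let $v_\varepsilon$ be the monomial valuation with $v_\varepsilon(x)=1$ and $v_\varepsilon(y)=\varepsilon$. Let $d$ be the number of positive slopes along $Z$. For $j\le d$ write $f_j=a_jx^{-s_j}+\cdots$, with *leading coefficient* $a_j\in k(Z)^{\rm sep}$. Extend the valuation $\operatorname{ord}_z$ to $k(Z)^{\rm sep}$ in any way.

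**Lemma 1.2.1.** *For small rational $\varepsilon>0$, the $d$ largest slopes at $v_\varepsilon$ are the numbers $s_j-\varepsilon\operatorname{ord}_z a_j$. In particular,*
$$\operatorname{ord}_z(a_1\cdots a_i)\ge-F_i(Z')\qquad(i\le d).\tag{2}$$

*Proof.* The values have representatives in an extension of the function field of degree at most $e\cdot r!<p$. Its Galois closure has degree prime to $p$.

Replacing $x$ by $x/y^m$ amounts to blowing up, and only reparametrizes the $v_\varepsilon$ near $\varepsilon=0$. For large $m$ the branch locus lies in $xy=0$. By Abhyankar's lemma, the $f_j$ are then defined after étale localization and extraction of prime-to-$p$ roots of $x$ and $y$. After increasing $m$, the nonzero $f_j$ and their nonzero differences are units times monomials. For those with a pole along $Z$, the exponent of $x$ is prime to $p$. So for such a function $f$ and small $\varepsilon$, the slope of $\mathcal L(f)$ at $v_\varepsilon$ is $-v_\varepsilon(f)$.

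Let $f$ be a value of multiplicity $m_f$. By continuity, $E\otimes\mathcal L(-f)$ has at $v_\varepsilon$ a summand of rank $m_f$ whose slopes tend to $0$ with $\varepsilon$. If $f$ has a pole, the corresponding summand of $E$ has pure slope $-v_\varepsilon(f)$. The summands for distinct values have no common subquotient, by (S1). This proves the first assertion.

Inequality (2) follows from the convexity bound $F_i(v_\varepsilon)\le F_i(Z)+\varepsilon F_i(Z')$. ∎

We call $z$ *linear* for $E$ if $F_i(v_1)=F_i(Z)+F_i(Z')$ for all $i$. By convexity, this means that every slope is linear on the monomial cone.

**Corollary 1.2.2.**

1. *If $z$ lies on a single branch and all $\operatorname{ord}_z a_j$ vanish, then $z$ is linear.*
2. *If $z$ is linear, each couple $(s_j,-\operatorname{ord}_z a_j)$ is one of the couples $(s_i(Z),s_i(Z'))$. These have nonnegative entries and form a chain for the product order.*

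*Proof.* (1) The function $\varepsilon\mapsto F_i(v_\varepsilon)$ is convex and at most $F_i(Z)$. For $i\le d$ it is constant near $0$, hence constant. For $i>d$ it lies between $F_d(v_\varepsilon)$ and $F_i(Z)=F_d(Z)$.

(2) Compare Lemma 1.2.1 with the formula $s_i(v_\varepsilon)=s_i(Z)+\varepsilon s_i(Z')$. ∎

Assertion (2) persists on charts, where the entries are multiplied by the ramification indices.

### 1.3. Boundedness and lifting

Consider a sequence $(X_\nu,D_\nu,E_\nu)$ of complexity at most $c$, over fields $k_\nu$ whose characteristics tend to infinity. Fix a nonprincipal ultrafilter, to which "almost all $\nu$" refers. The ultraproduct $\mathbf k$ of the $k_\nu$ is algebraically closed of characteristic zero. The equations of the $(X_\nu,D_\nu)$ define a projective pair $(\mathbf X,\mathbf D)$ over $\mathbf k$.

Any finite collection of varieties, maps and functions over $\mathbf k$ is defined over a finitely generated ring $A\subset\mathbf k$. This ring maps to $k_\nu$ for almost all $\nu$, so the collection has *fibres*. Assertions about fibres are understood for almost all $\nu$.

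**Lemma 1.3.1.** *Let $\mathbf Y$ be a projective pair, generically finite and dominant over $\mathbf X$, whose boundary contains the inverse image of $\mathbf D$. Let $\mathbf g$ be a function regular off the boundary. Along each branch $\mathbf Z$, the slopes of $E_\nu\otimes\mathcal L(-g_\nu)$ are independent of $\nu$, and its leading coefficients are the fibres of elements algebraic over $\mathbf k(\mathbf Z)$.*

*Proof.* The valuation of $\mathbf Z$ restricts to a divisorial valuation of $\mathbf k(\mathbf X)$. By Zariski's lemma, it is reached by blowing up its centre finitely many times. Each step extracts a monomial valuation, so (S2) bounds the slopes of $E_\nu$ there. The extension to $Y_\nu$ is tame, so (S1) bounds the slopes of the twist. They lie in $\frac1e\mathbb Z$, hence are constant for almost all $\nu$. In particular 1.1.4 and 1.2.1 apply.

Put $S_i=\sum_Z F_i(Z)\,Z$. For $i\le d$, view $(a_1\cdots a_i)^e\,x^{-eF_i(Z)}$ as a multivalued rational section of $\mathcal O(eS_i)|_Z$. It has at most $2^r$ conjugates, and it is integral by (2). The coefficients of its minimal polynomial are therefore global sections of bounded powers of this line bundle.

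These line bundles are defined over $\mathbf k$, and their finite-dimensional spaces of sections commute with passage to the fibres. So the minimal polynomials are the fibres of one polynomial over $\mathbf k(\mathbf Z)$. Taking quotients and $e$-th roots gives the assertion for each $a_i$. ∎

**Proposition 1.3.2.** *On each branch of such a pair $\mathbf Y$, the values of $E_\nu$ are the fibres of functions on a chart defined over $\mathbf k$.*

*Proof.* Let $f_\nu$ be a sequence of values. Suppose $\mathbf g$ is a function on a chart such that $f_\nu-g_\nu$ has pole order $m>0$. We start with $\mathbf g=0$.

By resolution of singularities over $\mathbf k$, the chart is birational to a projective pair as in 1.3.1, on which our branch appears and whose boundary contains the poles of $\mathbf g$. So the leading coefficient of $f_\nu-g_\nu$ is the fibre of an algebraic element. After étale localization it extends to a function $\mathbf a$ on the chart. Replacing $\mathbf g$ by $\mathbf g+\mathbf a x^{-m}$ lowers $m$. ∎

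**Proposition 1.3.3.** *Suppose $n=\dim\mathbf X\ge2$. There is a projective pair $\mathbf Y\to\mathbf X$, which is an isomorphism over $\mathbf X\setminus\mathbf D$ and has the inverse image of $\mathbf D$ as boundary, with the following property. Only finitely many boundary points of codimension two in $Y_\nu$ fail to be linear for $\operatorname{End}E_\nu$, and their images have codimension at least three in $X_\nu$.*

*Proof.* Consider all projective pairs $\mathbf Y\to\mathbf X$ of this kind. Define the divisors $S_i$ using $\operatorname{End}E_\nu$, to which 1.3.1 also applies. Let $H$ be the pullback of the hyperplane class.

By 1.2.2(1), a nonlinear point is a crossing, or a zero or pole of a leading coefficient. So the nonlinear points are among the fibres of finitely many points of $\mathbf Y$.

Suppose $F_i(Z)>0$, and put $i'=\min(i,d)$. The norm of the section used in 1.3.1 shows that $S_{i'}|_Z$ is $\mathbb Q$-effective. The divisor $S_i-S_{i'}$ is effective and does not contain $Z$. Hence $S_i\cdot Z\cdot H^{n-2}\ge0$. Therefore
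$$\sum_i S_i^2\cdot H^{n-2}\in e^{-2}\,\mathbb Z_{\ge0}.$$
Choose $\mathbf Y$ minimizing this number.

Suppose a nonlinear point $\mathbf z$ has image of codimension two. Take a further modification $\mathbf Y'\to\mathbf Y$ on which its valuation $v_1$ is a branch. The new $S_i$ differs from the pullback of the old one by an exceptional divisor $G_i$, so our number changes by $\sum_i G_i^2\cdot H^{n-2}$.

Restrict to the surfaces cut out by $n-2$ general hyperplanes. The $G_i$ remain exceptional. One of them is nonzero there, since the surface in $\mathbf Y$ meets the closure of $\mathbf z$. The intersection form on exceptional curves is negative definite, which contradicts minimality. ∎

We fix this $\mathbf Y$, and take $\mathbf Y=\mathbf X$ if $n=1$.

**Proposition 1.3.4.** *There is an integer $s\ge1$ such that, for almost all $\nu$, the morphism of pairs $Y_\nu\to X_\nu$ has a projective lift to $W(k_\nu)$, which is an isomorphism off the boundary, and each value $f$ lifts to a class $\tilde f$, with the following properties.*

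- **(a)** *The map $f\mapsto\tilde f$ commutes with morphisms of charts. It preserves pole orders, which are at most $s$. It preserves relations $\sum\pm f=0$ having at most $c$ terms.*
- **(b)** *Let $z$ be a point of codimension two on a chart. Let $h$ be regular off the boundary near $z$, with poles of order at most $s$. Suppose $h$ induces a value on one branch through $z$, or on each of two branches. Then, étale locally at $z$, it has a lift $\tilde h$ that is regular off the boundary, has poles of order at most $s$, and induces the lifts of these values.*

*Proof.* Spread out $\mathbf Y\to\mathbf X$ over a ring $A$, together with the charts and functions of 1.3.2 and the Galois action on their classes. There are finitely many possible relations in (a). We arrange that those which are true over $\mathbf k$ hold over $A$, and that the others fail in every fibre.

Property (b) is immediate at points covered by these charts. The remaining points are the fibres of finitely many points $\mathbf z$. At such a point, let $O_m$ be the strict henselization with $x^{1/m}$ and $y^{1/m}$ adjoined. For a suitable multiple $m$ of $e$, the values on the two branches lie in
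$$O_m[1/xy]\big/O_m[1/y]\qquad\text{and}\qquad O_m[1/xy]\big/O_m[1/x].$$
A value is induced by a function regular off the boundary of a chart exactly when it is invariant under the appropriate subgroup of $\mu_m^2$ and, if there is only one branch, has zero image in
$$O_m[1/xy]\big/\big(O_m[1/x]+O_m[1/y]\big).$$
Two invariant values on different branches are induced by one function exactly when they have the same image in this module.

These are again finitely many equalities. Enlarge $A$ so that the false ones fail in every fibre, and so that functions witnessing the true ones are defined over $A$. Let $s$ bound all pole orders that occur. A given $h$ differs from the fibre of a witness by a function without pole on the branches concerned, and we lift that difference with the same bounds.

Finally, we may take $A$ smooth over $\mathbb Z$. Then $A\to k_\nu$ lifts to $W(k_\nu)$. ∎

## 2. Continuation of a connection towards the boundary

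### 2.1. Continuation by Frobenius

**Proposition 2.1.1.** *Let $E$ be an overconvergent $F$-isocrystal on a formally lifted pair, with slopes at most $s$. Let $T>0$ be rational, with $2sT\le p-1$. Then $E$ has a canonical extension $E^\natural$ to a connection on $\Omega(T)$, compatible with étale pullback.*

*If (1) holds near the rim of $\Delta_Z$, with lifted functions of pole order at most $s$, then it holds for $E^\natural$ on $\omega^T\le|x|<1$.*

*Proof.* Work in coordinates. The map $\varphi:t_i\mapsto t_i^p$ is a $K$-linear lift of the relative Frobenius. It makes $\Omega(T/p)$ a $\mu_p^n$-torsor over the space $\Omega(T)$ of the Frobenius twist.

The conjugates of $E$ by powers of $\sigma$, and their Frobenius pullbacks, form a family $(E_j)_{j\in\mathbb Z}$ on the successive twists, with $E_0=E$ and $\varphi^*E_{j+1}\simeq E_j$. There are finitely many up to conjugation. So they are all defined on a common $\Omega(T_0)$, with toric radius at least $\omega^{sT_0}$ at its Shilov points. We may take $T_0=T/p^m$.

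*Existence.* Suppose all the $E_j$ extend to $\Omega(T')$, where $T'\le T/p$, with radius at least $\omega^{sT'}$ at the Shilov points. This exceeds $\omega=|\zeta_p-1|$. By the maximum principle, the Taylor series defines an action of $\mu_p^n$. Descent gives the Frobenius antecedent on $\Omega(pT')$, whose radius is the $p$-th power of the original one ([K1, §2.3], [K5, Theorem 10.4.2]). The antecedent of $E_j$ extends $E_{j+1}$.

Iterating, we get extensions to $\Omega(T)$ such that the isomorphisms $\varphi^*E_{j+1}\simeq E_j$ extend to $\Omega(T/p)$. Call such a family *compatible*.

*Uniqueness.* Suppose two compatible families are identified on $\Omega(T')$, with $T'\le T/p$. This identifies their pullbacks by $\varphi$ on $\Omega(T')$. That identification is $\mu_p^n$-equivariant on a smaller strict neighbourhood, hence everywhere. So it descends to $\Omega(pT')$. Thus compatible families are unique. The same proof works on generic annuli.

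Frobenius lifts from different coordinates differ by factors congruent to $1$ modulo $p$. Our radii are at least $\omega^{sT}\ge p^{-1/2}$, so the Taylor isomorphism comparing the two pullbacks converges. Compatibility is therefore independent of the coordinates, and the local extensions glue.

*The decomposition.* By uniqueness, it suffices to check that the right side of (1) and its Frobenius twists form a compatible family. Near the rim, the Frobenius isomorphism respects the terms. On each term it is the product of a horizontal map between the regular factors, which has Laurent polynomial entries, and of
$$\exp\big(\pm\pi(f^p-f+ph)\big),$$
where $h$ has pole order at most $ps$.

For $|x|\ge\omega^{T/p}$ we have $|f|\le p^{1/(2p)}$ and $|ph|\le p^{-1/2}$. Dwork's series $\exp\pi(X^p-X)$ has radius $p^{(p-1)/p^2}>p^{1/(2p)}$. So this product converges. ∎

### 2.2. Splitting, and the Fuchs theorem with parameters

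**Lemma 2.2.1.** *Let $S$ be a reduced affinoid algebra and $N$ a finite projective $S$-module. Let $\partial$ be a power-bounded operator on $N$ satisfying the Leibniz rule for a derivation that maps $S^\circ$ into $\pi S^\circ$.*

1. *There is a monic $P\in S^\circ[X]$ such that $P(\partial)$ is topologically nilpotent.*
2. *If such a $P$ is a product of pairwise comaximal factors $P_\lambda$, then $N=\bigoplus N_\lambda$, where $N_\lambda$ is a $\partial$-stable submodule on which $P_\lambda(\partial)$ is topologically nilpotent.*

*Proof.* Since $S^\circ$ is noetherian, $N$ has a finitely generated $\partial$-stable lattice $\Lambda$. The operator $\partial$ is linear on $\Lambda/\pi\Lambda$, so (1) follows from Cayley–Hamilton.

For (2), it suffices to treat two factors. Choose a polynomial congruent to $1$ modulo one factor and to $0$ modulo the other, and let $Q$ be its value at $\partial$. Then $Q^2-Q$ is nilpotent on $\Lambda/\pi^m\Lambda$. This module is therefore the direct sum of the generalized kernels of $Q$ and $Q-1$.

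The ring generated by $S^\circ$ and $\partial$ is commutative modulo $\pi$, so $\operatorname{ad}Q$ is nilpotent on it modulo $\pi^m$. Hence this ring preserves both generalized kernels. Now pass to the limit over $m$. ∎

Write $\mathrm{Ann}(I)$ for the annulus $\{|t|=\omega^w,\ w\in I\}$, where $I$ is a compact interval. Fix $\Gamma\subset\mathbb Z_{(p)}\cap[0,1)$ with at most $r$ elements, and put $\chi(X)=\prod_{\gamma\in\Gamma}(X-\gamma)^r$.

Let $N$ be a vector bundle on $B\times\mathrm{Ann}(I)$, with an operator $\theta$ over $t\,\partial/\partial t$. Call $N$ *Fuchsian* if $N=N_0\otimes_{\mathcal O(B)}\mathcal O$, where $N_0$ is a finite projective $\theta$-stable $\mathcal O(B)$-module killed by $\chi(\theta)$. The same formula then extends $N$ across $t=0$. The module $N_0$ is the kernel of $\chi(\theta)$, so operators commuting with $\theta$ preserve it.

**Lemma 2.2.2.**

1. *Let $B$ be a smooth connected affinoid. If $N$ is Fuchsian over each Shilov point of $B$, it is Fuchsian on $B\times\mathrm{Ann}(I')$ for every $I'$ in the interior of $I$ that contains an integer.*
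2. *Let $x$ define a smooth irreducible divisor on a smooth connected affine formal scheme. On its generic fibre write $|x|=\omega^u$. Put $T=80r^3s$, and let $N$ be defined on $\{2\le u+w\le T\}$. Suppose that $N$ is Fuchsian over the Gauss point $u=0$, and that $x^s\theta$ is power-bounded. Then $N$ is Fuchsian on $\{u\le6,\ |w-T/2|\le1\}$.*

*Proof.* Put
$$P_{\gamma,l}(X)=\prod_{\substack{\gamma'\in\Gamma,\ |j|\le l\\(\gamma',j)\ne(\gamma,0)}}\frac{X-\gamma'-j}{\gamma-\gamma'-j},\qquad Q_l=\sum_{\gamma\in\Gamma}\big(1-(1-P_{\gamma,l})^r\big)^r.$$
Then $Q_l\equiv1$ modulo $\chi(X)$, and $Q_l\equiv0$ modulo $\chi(X-j)$ for $0<|j|\le l$.

For each $\gamma'$, the product of the denominators has $p$-adic valuation $2l/(p-1)+O(\log l)$, because $\Gamma$ is rational. On $\mathbb Z_p$, the product of the numerators, with a bounded number of factors omitted, has valuation at least $2l/(p-1)-O(\log l)$. Two bounds follow:

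- $Q_l$ and its first $r$ derivatives are bounded by $l^{O(1)}$ on $\mathbb Z_p$;
- $\deg Q_l\le(2l+1)r^3$, and the coefficients of $Q_l$ are bounded by $l^{O(1)}\omega^{-(2l+1)r^3}$.

On a Fuchsian module, write a section as $\xi=\sum t^j\xi_j$ with $\xi_j\in N_0$. By the first bound, $Q_l(\theta)\xi$ converges to $\xi_0$ on the interior of the annulus. At distance $\delta$ from the ends of $I$, the error is at most $l^{O(1)}\omega^{l\delta}$.

(1) By the maximum principle, $\Pi\xi=\lim Q_l(\theta)\xi$ exists on $B\times\mathrm{Ann}(I')$ and lies in $N_0:=\ker\chi(\theta)$. In the same way, $\xi=\sum t^j\,\Pi(t^{-j}\xi)$.

Let $t_0$ be a power of $\pi$ in $\mathrm{Ann}(I')$. Evaluation $N_0\to N|_{t=t_0}$ is injective, as one sees at the Shilov points. It is surjective, because $\sum t_0^j\,\Pi(t^{-j}\xi)$ maps to $\xi(t_0)$. So $N_0$ is projective of the right rank. The map $N_0\otimes\mathcal O\to N$ has dense image, so it is an isomorphism.

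(2) Take $|w-T/2|\le2$. The norm of $(Q_{l+1}-Q_l)(\theta)\xi$ is at most
$$l^{O(1)}\omega^{l(T/2-4)}\ \text{ at }u=0,\qquad l^{O(1)}\omega^{-2lr^3(12s+1)}\ \text{ at }u=12.$$
The second estimate uses the coefficient bound and the power-boundedness of $x^s\theta$. The logarithm of the norm is convex in $u$, and
$$T/2-4>2r^3(12s+1).$$
So the norm decreases geometrically at $u=6$. Thus $\Pi\xi$ exists for $u\le6$, and it is killed by $\chi(\theta)$.

Over $u=0$ the sections $\Pi\xi$ contain a basis. Its determinant is a nonzero analytic section, so it is also nonzero over the Shilov point $u=6$. Over that point, these sections and their derivatives generate a differential submodule of full rank, which must be the whole module.

Hence $N$ is there a quotient of a Fuchsian module. The kernel is stable under $\Pi$ and $t^{\pm1}$ on the interior of the annulus, so the quotient is Fuchsian on that interior. Now apply (1). ∎

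### 2.3. Extension across codimension three

**Lemma 2.3.1.** *Let $\mathfrak X$ be a smooth formal $\mathcal O_K$-scheme. Let $C$ be closed of codimension at least three in its special fibre, and put $\mathfrak U=\mathfrak X\setminus C$. Every reflexive coherent sheaf on $\mathfrak U_K$ extends uniquely to a reflexive coherent sheaf on $\mathfrak X_K$.*

*Proof.* Functions extend across $C$, hence so do sections of reflexive sheaves. This gives uniqueness and reduces us to $\mathfrak X=\operatorname{Spf}A$.

Let $\mathcal G$ be a flat formal model of the dual sheaf, and put $R=R\mathrm{Hom}_{\mathfrak U}(\mathcal G,\mathcal O)$. This complex is derived $\varpi$-complete. Extend $\mathcal G/\varpi$ to a finite $A/\varpi$-module $G$. Since $A/\varpi$ has depth at least three along $C$,
$$H^i(R/\varpi)=\operatorname{Ext}^i_{A/\varpi}(G,A/\varpi)\qquad(i\le1).$$
These modules are finite. Hence $H^0(R)$ is finite over $A$.

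Let $J$ be the $\varpi$-power torsion of $H^1(R)$. Then $J/\varpi J$ embeds in $H^1(R/\varpi)$, so $J=J[\varpi^m]+\varpi J$ for some $m$. Thus $\varpi^mJ$ is a divisible submodule of a derived complete module, and is zero.

Let $f\in A$ vanish on $C$. The complex $R\mathrm{Hom}_{D(f)}(\mathcal G,\mathcal O)$ is the derived completion of $R[1/f]$, as one checks modulo $\varpi$. Since $J$ has bounded exponent, its $H^0$ is $H^0(R)\otimes_AA\langle1/f\rangle$. So $H^0(R)$ extends $\mathcal G^\vee$. Invert $p$ and take the double dual. ∎

## 3. Overconvergence implies algebraicity

### 3.1. Prolongation at a point of codimension two

Fix $\nu$ as in 1.3.4, and drop it from the notation. Put $T=80r^3s$, where $r$ is the rank of $E$. For almost all $\nu$ we have $2sT\le p-1$, so $E^\natural$ is defined on $\Omega(T)$ in every chart of $Y$.

On each generic disc put
$$\overline E_Z=\bigoplus_f\mathcal L(\tilde f)\otimes\overline R_f.$$
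This is a vector bundle with meromorphic connection that extends $E^\natural$. It depends only on the classes $\tilde f$, by 1.1.2. It descends to $L$ by 1.3.4(a).

**Definition 3.1.1.** A *prolongation* of $E$ on a chart is a vector bundle on the whole generic fibre of the chart, identified with $E$ on a strict neighbourhood, that induces $\overline E_Z$ on each generic disc.

**3.1.2.** A function on a strict neighbourhood that extends to every generic disc extends to the whole generic fibre. Indeed, after scaling, its reduction is regular along every branch. We subtract a lift of this reduction, divide by $\varpi$, and iterate.

The same holds for sections of vector bundles. So a prolongation is unique up to unique isomorphism, and it is preserved by the operators $(t_1\cdots t_n)^s\theta_i$.

**Proposition 3.1.3.** *If $z$ is linear for $\operatorname{End}E$, then $E$ has a prolongation on some chart at $z$.*

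*Proof.* We freely replace the chart by smaller étale neighbourhoods of $z$. Let $x,y$ be as in 1.2 on the chart, and write $|x|=\omega^u$, $|y|=\omega^w$. If $z$ lies on a single branch, go directly to Step 3 with $N=E^\natural$ and $g=\tilde g=0$.

Otherwise put $\Sigma=\{2\le u+w\le T\}$. This affinoid has four Shilov points, two on each generic disc. A *block* is a horizontal direct summand of $E^\natural|_\Sigma$ that, on each generic annulus, is a sum of some of the terms of (1). The corresponding $f$ are its values.

*Step 1. The connection $E^\natural|_\Sigma$ is a sum of blocks $N$ with the following property: on one of the two branches, all values of $N$ are induced by one function $g$, regular off the boundary and with poles of order at most $s$.*

Start with a block $N$ and a function $g$, initially $0$. Let $a$ and $b$ be the largest pole orders of $f-g$, for $f$ a value of $N$ on $Z$ and on $Z'$ respectively. If $ab=0$ we are done. Otherwise we will either split $N$ or lower $a+b$.

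Let $\alpha_f$ be the restriction of $x^ay^b(f-g)$ to $Z$, for $f$ a value on $Z$. Define $\beta_f$ on $Z'$ in the same way. Twist $N$ by a lift of $-g$ with poles of order at most $s$, and consider
$$\partial=\pi^{-1}x^ay^b\theta_x .$$
On $\Sigma$ we have $|\pi^{-1}x^ay^b|\le\omega$. At a Shilov point, 1.1.2 shows that $\partial$ acts on the term $f$ as a scalar plus an operator of norm less than $1$. The scalar reduces to
$$-a\alpha_f\ \text{ on }Z,\qquad(\theta_x-a)\beta_f\ \text{ on }Z'.\tag{3}$$
The choice of lifts does not affect (3), since $|p|\,\omega^{-sT}<1$. By the maximum principle, $\partial$ is power-bounded.

Apply 2.2.1(1) on $\{u+w=2\}$, whose reduction is $(Z\cup Z')\times\mathbb G_m$. It shows that the elements (3) are integral over $\mathcal O(Z)$ and $\mathcal O(Z')$. As $0<a<p$, the $\alpha_f$ are integral. By symmetry, so are the $\beta_f$. Each $\beta_f$ has degree less than $p$, so it is a Puiseux series in $x$ at $z$, and $\theta_x\beta_f$ vanishes there. The elements (3) therefore specialize at $z$ to the elements $-a\alpha_f(z)$ and $-a\beta_f(z)$.

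Suppose first that at least two distinct specializations $\lambda$ occur. On each branch, form the polynomial whose roots are the elements (3), and factor it according to $\lambda$ by Hensel's lemma. Multiply the factors by powers of a lift of $X-\lambda$, so that their degrees on the two branches agree. They then agree on $Z\cap Z'$, so they glue and lift to monic polynomials $P_\lambda$ on the chart.

After shrinking, the $P_\lambda$ are pairwise comaximal. By (3), $(\prod P_\lambda)(\partial)$ is topologically nilpotent. Lemma 2.2.1(2) now splits $N$. At a Shilov point, the summand $N_\lambda$ is the sum of the terms with specialization $\lambda$. Its projector is thus horizontal there, and hence everywhere. So the $N_\lambda$ are blocks, and at least two are nonzero.

Suppose next that there is only one specialization. If two of the $\alpha_f$ differ, their difference vanishes at $z$. The corresponding value of $\operatorname{End}E$ then gives, in 1.2.2(2), a couple $(a,b')$ with $b'<b$. Likewise, two different $\beta_f$ give a couple $(a',b)$ with $a'<a$. These two couples cannot belong to one chain.

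So, by symmetry, we may assume that all the $\alpha_f$ equal one element $\alpha$. It is integral and Galois invariant, so it lies in $\mathcal O(Z)$. Extend $\alpha$ to the chart and replace $g$ by $g+\alpha x^{-a}y^{-b}$. This lowers $a$ and does not increase $b$. Step 1 follows by induction.

*Step 2. Filling in the first branch.*

Take one of these blocks, and say that $g$ induces its only value on $Z'$. Choose $\tilde g$ by 1.3.4(b). Then $N\otimes\mathcal L(-\tilde g)$ is regular on the generic annulus of $Z'$. The operator $x^s\theta_y$ is power-bounded on it, as one checks at the four Shilov points.

By 2.2.2(2), it is Fuchsian in $y$ on $\{u\le6,\ |w-T/2|\le1\}$. It therefore extends to a vector bundle on $\{u\le6,\ u+w\ge2\}$, including the locus $y=0$. All the $\theta_i$ act on this extension.

*Step 3. Filling in the remaining branch.*

The bundle $N\otimes\mathcal L(-\tilde g)$ is now defined on all of $\mathcal Z_K\times\{2\le u\le6\}$. Both Shilov points of this affinoid lie on the generic disc of $Z$.

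Repeat the procedure of Step 1 on this affinoid, with $b=0$ and using only the branch $Z$. The $\alpha_f$ are again integral. A nonzero difference of two of them cannot vanish at $z$, because the couples in 1.2.2(2) have nonnegative entries. So at each stage we either split the bundle, or lower $a$ by a correction with poles only along $Z$.

We end with summands each having a single value on $Z$. This value is induced by a function $h$ such that $h-g$ has poles only along $Z$. By 1.3.4(b), there is a lift $\tilde h$ inducing the lifted value, such that $\tilde h-\tilde g$ has poles only along $Z$.

Twist the summand by $\mathcal L(\tilde g-\tilde h)$. It becomes regular on the generic annulus. By 2.2.2(1), it is Fuchsian on $\{3\le u\le5\}$, so it extends across $x=0$.

*Step 4. Conclusion.*

Undo the twists and take the sum of all the extensions. We obtain a vector bundle on $\{u+w\ge2\}$, or on $\{u\ge2\}$ if there is one branch. It agrees with $E^\natural$ on the overlap with $\Omega(3)$. Glue the two. By construction, the result induces $\overline E_Z$ on each generic disc. ∎

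### 3.2. Proof of the main result

Suppose the theorem fails for some $c$. Choose counterexamples whose characteristics tend to infinity, and apply 1.3 to this sequence. Fix $\nu$ as in 3.1. We will construct $M$ on the lift given by 1.3.4, which is a contradiction.

If $n=1$, the generic discs are the residue discs of the boundary, so prolongations exist by definition. If $n\ge2$, Propositions 1.3.3 and 3.1.3 give prolongations on charts covering an open subset $Y^\circ\subset Y$. This subset contains the complement of the boundary, the generic points of the branches, and all linear points. So the image $C$ of $Y\setminus Y^\circ$ has codimension at least three in $X$. For $n=1$ put $C=\emptyset$.

By 3.1.2 and étale descent, the prolongations glue, equivariantly for the groups of roots of unity. Taking invariants gives a coherent sheaf on the tube of $Y^\circ$. Its direct image to the tube of $X\setminus C$ is coherent, by Kiehl's proper mapping theorem. By 2.3.1, the double dual of this direct image extends to a reflexive coherent sheaf $\overline M$ on $\mathcal X_K^{\rm an}$.

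The connection has poles of bounded order along $\mathcal D_K$, by 3.1.2. It extends across the tube of $C$, since sections of $\overline M$ do. By GAGA, the sheaf $\overline M$ and its meromorphic connection are algebraic. Let $M$ be the restriction to $(\mathcal X\setminus\mathcal D)_K$. It carries an integrable connection, so it is locally free.

*Assertion (1).* For large $m$, we have $M\simeq E$ on $\Omega(1/m)$ away from the tube of $C$. Locally, $\Omega(1/m)$ has the Cohen–Macaulay formal model defined by
$$\tau\,(t_1\cdots t_n)^m=\pi.$$
The inverse image of $C$ has codimension at least two in its special fibre. So the isomorphism and its inverse extend to all of $\Omega(1/m)$.

*Assertion (2).* The morphism $Y\to X$ is an isomorphism at the generic points of $D$. The formal decomposition of $M$ there is given by $\overline E_Z$, and $f\mapsto\tilde f$ preserves pole orders.

*Assertion (3).* Restriction is injective. Conversely, take a horizontal tensor of $E$ of degree at most $c$. Near the rim of a generic disc, it lies in the terms for which $\sum\pm f=0$, because the other terms have positive slope. For these terms $\sum\pm\tilde f=0$ as well, by 1.3.4(a).

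These terms are therefore tensor products of regular connections and their duals, and their horizontal sections are Laurent polynomials. By 3.1.2 the tensor extends meromorphically over the tube of $Y^\circ$. It then extends across $C$, and is algebraic by GAGA. ∎

### 3.3. Application: holonomic modules and monodromy groups

**Corollary 3.3.1.** *Under the hypotheses of the theorem, let $\mathfrak X$ be the formal completion of $\mathcal X_{\mathcal O_K}$. The overholonomic $\mathcal D^\dagger_{\mathfrak X,\mathbb Q}$-module attached to $E$ is obtained from the algebraic holonomic $\mathcal D_{\mathcal X_K}$-module $M(*\mathcal D)$ by extending scalars to $\mathcal O_{\mathfrak X}({}^\dagger D)_{\mathbb Q}$.*

*In particular, let $E$ be an overconvergent $F$-isocrystal on $\mathbb A^n_k$. If $p$ is large in terms of $n$, the rank and the slopes at infinity, then $E$ has a basis in which the connection matrices are polynomials.*

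*Proof.* The first assertion restates (1). For the second, every lift of $(\mathbb P^n,\text{hyperplane})$ is the standard one, and $M$ is free by the Quillen–Suslin theorem. ∎

Katz [Kz] compared monodromy groups with differential Galois groups for families of exponential sums, starting from characteristic zero. The next statement starts from an isocrystal in characteristic $p$.

**Corollary 3.3.2.** *Suppose that $(X,D,E)$ has complexity at most $c$, and that the Tannakian group $G_E$ of the underlying overconvergent isocrystal is connected and semisimple. If $p$ is large in terms of $c$, then $M$ can be chosen with differential Galois group $G_E$.*

*Proof.* Up to conjugation over an algebraically closed field of characteristic zero, $\mathrm{GL}_r$ has finitely many connected semisimple subgroups. By Chevalley's theorem, each is the stabilizer of its invariant tensors of degree at most some $c'$, depending only on $c$. Apply the theorem with $\max(c,c')$ in place of $c$.

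Take fibres at a $W$-point of $\mathcal X\setminus\mathcal D$, and let $G_M$ be the differential Galois group. Restriction to strict neighbourhoods is an exact tensor functor sending $M$ to $E$, so $G_E\subset G_M$. By (3), $G_M$ fixes the tensors that define $G_E$. Hence $G_M=G_E$. ∎
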